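# Submodular function minimization beyond the $1/\varepsilon^2$ barrier

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a randomized algorithm that minimizes a submodular function $f:2^{[n]}\to[-1,1]$ to additive error $\varepsilon$ with $\tilde O(n/\varepsilon^{4/3})$ value queries and as many further operations. The best previous bound nearly linear in $n$ was $\tilde O(n/\varepsilon^2)$. For integer-valued $f$ with $|f|\le M$, we give a deterministic polynomial-time algorithm that finds an exact minimizer with $O(nM\log^3 n)$ queries. The previous bounds were $\tilde O(nM^2)$ with randomization and $O(nM^3\log n)$ without.

## 1. Introduction

Let $V=\{1,\dots,n\}$ with $n\ge2$, and let $f:2^V\to\mathbb R$ be submodular and given by an exact value oracle. Chakrabarty, Lee, Sidford and Wong [CLSW] gave the first subquadratic algorithms for two problems:

- minimizing $f$ to additive error $\varepsilon$ when $|f|\le1$;
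- minimizing $f$ exactly when it is integer-valued and $|f|\le M$.

The table lists query bounds. The notation $\tilde O$ hides factors polylogarithmic in $n$, $1/\varepsilon$ and $M$.

| | Additive error $\varepsilon$ | Exact, integer-valued |
|---|---|---|
| Chakrabarty–Lee–Sidford–Wong [CLSW] | $\tilde O(n^{5/3}/\varepsilon^2)$ | $O(nM^3\log n)$, deterministic |
| Hamoudi–Rebentrost–Rosmanis–Santha [HRRS] | $\tilde O(n^{3/2}/\varepsilon^2)$ | |
| Axelrod–Liu–Sidford [ALS] | $\tilde O(n/\varepsilon^2)$ | $\tilde O(nM^2)$, randomized |
| Jiang [Jia], Ene–Nguyen [EN], following [LSW] | $O(n^2\log n)$ | $O(n^2\log n)$ |
| **This paper** | $\tilde O(n/\varepsilon^{4/3})$ | $O(nM\log^3n)$, deterministic |

To our knowledge, the best previous bounds were therefore $\tilde O(\min\{n/\varepsilon^2,n^2\})$ and $\tilde O(\min\{nM^2,n^2\})$. We improve both.

**Theorem 1.** There is a randomized algorithm that, given a submodular $f:2^V\to[-1,1]$ and $\varepsilon\in(0,\frac12]$, returns a set $S$ with $f(S)\le\min f+\varepsilon$ with probability at least $2/3$. It uses $\tilde O(n/\varepsilon^{4/3})$ queries and $\tilde O(n/\varepsilon^{4/3})$ further operations.

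If, for a given $D$, each marginal $S\mapsto f(S\cup\{i\})-f(S)$ takes at most $D$ distinct values, both bounds can be replaced by $\tilde O(nD/\varepsilon)$.

**Theorem 2.** There is a deterministic algorithm that, given an integer $M\geq 1$ and a submodular $f:2^V\to\mathbb Z$ with $|f|\le M$, finds a minimizer with $O(nM\log^3n)$ queries and $\mathrm{poly}(n,\log M)$ further operations.

Repeating the first algorithm logarithmically many times and keeping the best set gives its guarantee with high probability, or in expectation. Applied to $f/M$ with $\varepsilon=1/(2M)$, it solves the integer problem with $\tilde O(nM^{4/3})$ queries and operations. This also improves the running time of [ALS].

Theorem 1 is a polynomial improvement for $\varepsilon=n^{-c}$ with $0<c<3/4$. At $\varepsilon=n^{-1/2}$, for example, it gives $\tilde O(n^{5/3})$ in place of $\tilde O(n^2)$. Theorem 2 is a polynomial improvement for $M=n^c$ with $0<c<1$. We do not know whether $\tilde O(n/\varepsilon)$ queries suffice for all real-valued functions.

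**Model.** An operation is a real arithmetic operation or a draw from a standard distribution (uniform, exponential, geometric, Poisson). As in [CLSW], query sets are passed implicitly. There a query is a prefix of a linked list. In Theorem 1 it is a union of $O(1)$ ranges of stored search trees, or the complement of such a set. Writing a set out costs $O(n)$ operations. The query bounds do not depend on this convention.

**Approach.** For Theorem 1, element $i$ is a particle with position $x_i$ and momentum $p_i$. We follow a noisy version of
$$\dot x=\operatorname{sgn}p,\qquad \dot p=-g(x),$$
where $g$ is the subgradient of the Lovász extension. The momenta receive $\tilde O(n/\varepsilon^2)$ random unit kicks, about as many as stochastic subgradient descent takes steps. The saving has three sources.

1. An entropy argument shows that the particles change direction only $\tilde O(n/\varepsilon)$ times in total.
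2. While a particle keeps its direction, submodularity makes its force monotone in time. A batch of about $1/\varepsilon$ kicks can then be simulated with $\tilde O(\varepsilon^{-1/3})$ queries.
3. The batches can be scheduled so that no change of direction is missed. Particles with large momentum are watched by random alarms. Particles with small momentum compute a safe horizon, and rare random reversals keep these horizons from being short too often.

Theorem 2 has a short independent proof based on radix sort.

**Credit for ideas.** The noiseless dynamics is continuous-time fictitious play; see [Har] for its convergence rate and [OvS] for its Hamiltonian structure. The kinetic energy $\|p\|_1$ is used for sampling in [NDL]. Counting crossings by comparing a process with its time reversal is in the spirit of [LZ]. Binary search on differences of subgradients comes from [CLSW]. Lemma 8 uses the logarithmic method [BS] and plays the role of the sampler in [ALS]. Lemma 9 combines adaptive randomized quadrature of monotone functions [Nov] with rejection sampling from unbiased estimates, as in [BR, CCDR].

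## 2. Preliminaries

Subtracting a constant, we assume $f(\emptyset)=0$. This at most doubles $\max|f|$. Write $f(i\mid S)=f(S\cup\{i\})-f(S)$.

The *greedy vector* $g^\pi$ of an ordering $\pi$ of $V$ has entries $g_i^\pi=f(i\mid\text{predecessors of }i)$. A point $x\in\mathbb R^n$ orders $V$ by decreasing $x_i$, with ties broken by index. Let $g(x)$ be the greedy vector of this ordering. The Lovász extension is $\hat f(x)=\langle g(x),x\rangle$.

We use three known facts. The first two are due to Edmonds and Lovász [Edm, Lov]. The third is from [JB, HK] and is also proved in [CLSW].

- **(F1)** $\langle g(y),x\rangle\le\hat f(x)$ for all $x,y\in\mathbb R^n$. Hence $\hat f$ is convex and $g(x)$ is a subgradient at $x$.
- **(F2)** $\hat f(\mathbf 1_S)=f(S)$, and $\hat f(cx+b\mathbf 1)=c\hat f(x)+bf(V)$ for $c>0$. For $x\in[0,1]^n$, some prefix $S$ of the ordering of $x$, possibly empty, has $f(S)\le\hat f(x)$.
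- **(F3)** $\|g^\pi\|_1\le3\max|f|$ for every $\pi$.

We also need the following monotonicity property.

- **(F4)** Let $\sigma\in\{\pm1\}$. If $\sigma(y_i-x_i)\ge\sigma(y_j-x_j)$ for all $j$, then $\sigma g_i(y)\ge\sigma g_i(x)$.

For $\sigma=1$, every predecessor of $i$ under $y$ is a predecessor under $x$, so (F4) is submodularity. For $\sigma=-1$, exchange $x$ and $y$. In particular,
$$\|y-x\|_\infty\le\tau\quad\Longrightarrow\quad g_i(x-2\tau e_i)\le g_i(y)\le g_i(x+2\tau e_i).\tag{1}$$

## 3. Integer-valued functions

**Lemma 3.** Let $f$ be integer-valued with $|f|\le2M$. Given an ordering $\pi$, its vector $g^\pi$, and any other ordering $\pi'$, one can compute $g^{\pi'}$ deterministically with $O(M\log^2n)$ queries.

*Proof.* First suppose that $\pi'$ arises from $\pi$ by moving a set $U$ to the front, keeping the order within $U$ and within $V\setminus U$. Elements of $U$ only lose predecessors, and the other elements only gain them. So $\delta=g^{\pi'}-g^\pi$ is nonnegative on $U$ and nonpositive on $V\setminus U$. By (F3) and integrality, $\delta$ has at most $12M$ nonzero entries.

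Let $I$ be an interval of $\pi'$ contained in $U$ or in $V\setminus U$. The sum $\sum_{i\in I}g_i^{\pi'}$ telescopes, and $g^\pi$ is known. Thus two queries give $\sum_{i\in I}\delta_i$. This sum is zero exactly when $\delta$ vanishes on $I$. Start from the intervals $U$ and $V\setminus U$, and recursively bisect those with nonzero sum. This finds $\delta$ with $O(M\log n)$ queries.

For general $\pi'$, number the elements $0,\dots,n-1$ in the order $\pi'$. For each bit, from least to most significant, move to the front the elements whose number has that bit equal to zero. This is radix sort, and it turns $\pi$ into $\pi'$ in $\lceil\log_2n\rceil$ moves of the above kind. ∎

*Proof of Theorem 2.* Vaidya's deterministic cutting-plane method [Vai; Bub, §2.3] minimizes a convex function $[0,1]^n\to[-2M,2M]$ to error $1/2$. It uses $O(n\log(nM))$ evaluations of the function and a subgradient, and $\mathrm{poly}(n,\log M)$ operations. Apply it to $\hat f$. By (F2) and integrality, the best prefix of the resulting point is a minimizer of $f$.

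The vector $g(x)$ determines $\hat f(x)$, so it suffices to compute greedy vectors. If $M\le n$, compute the first one with $n$ queries and all later ones by Lemma 3. The total is $O(nM\log^3n)$. If $M>n$, compute each one directly, for a total of $O(n^2\log(nM))=O(nM\log n)$. ∎

## 4. The particle process

The rest of the paper proves Theorem 1. We first define a random process without regard to its cost.

### 4.1 Parameters

Put $\gamma=1/n$, and replace the input function by $\gamma(f-f(\emptyset))/6$. Then
$$|f|\le\gamma/3,\qquad\|g(x)\|_1\le\gamma\le\tfrac12 .$$
For a sufficiently large absolute constant $C$, set
$$L=\lceil C\log_2(n/\varepsilon)\rceil,\qquad\rho=\frac{CL}{\varepsilon},\qquad\phi=\frac1{160L^2\rho}.$$
Let $T$ be the least power of two with $T\ge n^2\rho^2$. For large $C$,
$$n\rho^2\le\gamma T\le2n\rho^2,\qquad\log_2T\le L/100,\qquad\rho\ge64L .$$
The constants in $O(\cdot)$ below do not depend on $C$.

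### 4.2 Distances to thresholds

Fix $i\in V$ and a pair $\ell=(\sigma,a)$, where $\sigma\in\{\pm1\}$ and $a\in[1/T,1]$ is an integer power of two. For $x\in\mathbb Z^n$ define
$$d_{i,\ell}(x)=\min\{k\in\mathbb Z:\ \sigma g_i(x+\sigma ke_i)>a\}.$$
By (F4), $\sigma g_i(x+\sigma ke_i)$ is nondecreasing in $k$. Its extreme values occur when $i$ is first or last, so they do not depend on $x$. Hence $d_{i,\ell}$ is finite everywhere or nowhere. If it is finite, we call $\ell$ a *label* of $i$. Each $i$ has at most $L$ labels.

For a label, $d=d_{i,\ell}$ has the following properties.

- **(D1)** $d(x+\sigma ke_i)=d(x)-k$ for $k\in\mathbb Z$.
- **(D2)** If $\sigma(y_i-x_i)\ge\sigma(y_j-x_j)$ for all $j$, then $d(y)\le d(x)$.
- **(D3)** $|d(y)-d(x)|\le2\|y-x\|_\infty$.
- **(D4)** If $\|x\|_\infty\le T$, then $|d(x)|\le2T+1$.

(D1) is immediate, and (D2) follows from (F4). For (D3), put $k=\|y-x\|_\infty$. Then $d(x)-2k=d(x+2\sigma ke_i)\le d(y)$, and the same holds with $x$ and $y$ exchanged. (D4) holds because a shift by $2T+1$ makes $i$ first or last.

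### 4.3 Steps

The state at time $t$ is $(x^t,p^t)\in\mathbb Z^n\times(\mathbb Z+\frac12)^n$. Initially $x^0=0$ and $p^0=\frac12\mathbf 1$. Momenta are never zero.

Each particle divides the steps $1,\dots,T$ into its own consecutive *blocks*, as specified in §4.4. Some blocks are *critical*. A critical block has a length parameter $\tau\ge n$ and a label $\ell$.

Step $t$ has three parts.

1. **Flip.** Put $q_i^t=\phi/\tau$ if the current block of $i$ is critical with parameters $\tau,\ell$, and $q_i^t=0$ otherwise. Note that $\sum_iq_i^t\le\phi\le\frac12$. *Nominate* at most one particle, choosing $i$ with probability $q_i^t$. If $i$ is nominated and
$$d_{i,\ell}(x^{t-1}+\operatorname{sgn}p^{t-1})=d_{i,\ell}(x^{t-1}),\tag{2}$$
then *flip* $i$, that is, negate its momentum. Call the resulting momentum vector $\tilde p^t$.

2. **Move.** Put $s^t=\operatorname{sgn}\tilde p^t$, $x^t=x^{t-1}+s^t$ and $g^t=g(x^t)$.

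3. **Kick.** Draw independent $N_i^t\sim\mathrm{Poi}(|g_i^t|)$ and put
$$p_i^t=\tilde p_i^t-\operatorname{sgn}(g_i^t)N_i^t .$$
Also draw independent $A_i^t\sim\mathrm{Poi}(4L|g_i^t|/\rho)$. If $A_i^t\ge1$, particle $i$ has an *alarm* at step $t$.

The output is the prefix of the ordering of $x^T$ with the smallest value of $f$.

### 4.4 Blocks

Suppose that $t=0$, or that a block of $i$ has just ended with step $t<T$. Write $x=x^t$. The next block of $i$ begins with step $t+1$. All blocks are cut off at step $T$.

If $|p_i^t|>\rho$, the block is *hot*. It ends with the first step at which $i$ has an alarm.

Otherwise the block is *cold*. Let $m$ be the largest power of two not exceeding $\max\{16L,|p_i^t|/4\}$. Thus
$$m>8L,\qquad m>|p_i^t|/8,\qquad m\le\rho .$$
Let $\tau$ be the largest power of two in $[1,T]$ such that
$$\tau\cdot\max_\pm|g_i(x\pm2\tau e_i)|\le m .$$
Since $|g_i|\le1/n$, we have $\tau\ge n$. The block lasts $\tau$ steps. By (1),
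$$|g_i^u|\le m/\tau\quad\text{for every step }u\text{ of the block.}\tag{3}$$

If $\tau=T$, this is the last block of $i$, and we do not classify it further. If $\tau<T$, put $a=m/(2\tau)$. By maximality of $\tau$, we have $\max_\pm|g_i(x\pm4\tau e_i)|>a$. By monotonicity, we can fix a sign $\sigma$ with
$$\sigma g_i(x+4\sigma\tau e_i)>a .$$
There are two cases.

- If $\sigma g_i(x-2\sigma\tau e_i)>a$, the block is *productive*. By (1), $\sigma g_i^u>m/(2\tau)$ at each of its steps.
- Otherwise the block is *critical*, with $\ell=(\sigma,a)$. This pair is a label, and $-2\tau<d_{i,\ell}(x)\le4\tau$. By (D3),
$$|d_{i,\ell}(x^{u-1})|\le6\tau\quad\text{for every step }u\text{ of the block.}\tag{4}$$

## 5. Analysis of the process

Let $r_i^t=1$ if the kick at step $t$ changes the sign of the momentum of $i$, and $r_i^t=0$ otherwise. Define
$$Y=\sum_{t,i}r_i^tN_i^t,\qquad Q=\text{the number of flips},\qquad R=n+Y+Q .$$

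For each particle, cut the sequence of steps before each of its flips and after each of its sign-changing kicks. Call the pieces *runs*. There are at most $R$ runs in total. During a run of $i$, the direction $s_i^t$ is constant. By (F4), $s_i^tg_i^t$ is then nondecreasing.

For $s\in\{\pm1\}^n$ define
$$\lambda_i(x,s)=\sum_{\ell\text{ label of }i}\frac{\mathbf 1[d_{i,\ell}(x+s)\ne d_{i,\ell}(x)]}{1+|d_{i,\ell}(x)|},\qquad\Lambda=\sum_{t,i}\lambda_i(x^{t-1},s^t).$$
By (D2), each $d_{i,\ell}$ is monotone along a run of $i$. The steps that change it therefore start from distinct integers. By (D4), one label contributes at most $2(1+\ln(2T+2))\le L$ to $\Lambda$ per run. Hence
$$\Lambda\le L^2R.\tag{5}$$

If step $t$ lies in a critical block of $i$ with parameters $\tau,\ell$, then (4) gives
$$d_{i,\ell}(x^{t-1}+s)\ne d_{i,\ell}(x^{t-1})\quad\Longrightarrow\quad\lambda_i(x^{t-1},s)\ge\frac1{7\tau}.\tag{6}$$

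### 5.1 There are few changes of direction

Let $H$ denote Shannon entropy in nats.

**Lemma 4.** Let $Z,Z',J$ be discrete random variables of finite entropy, such that $(Z,J)$ and $(Z',J)$ determine each other. Let $\mathcal F$ be a history that determines $Z$, and put $P(j)=\Pr(J=j\mid\mathcal F)$. For any family of probability distributions $\tilde P(\cdot\mid z')$,
$$H(Z')-H(Z)\ge\mathbb E\ln\frac{\tilde P(J\mid Z')}{P(J)} .$$

*Proof.* Since $H(Z,J)=H(Z',J)$, the left side equals $H(J\mid Z)-H(J\mid Z')$. We have $H(J\mid Z)\ge H(J\mid\mathcal F)=-\mathbb E\ln P(J)$. Gibbs' inequality gives $H(J\mid Z')\le-\mathbb E\ln\tilde P(J\mid Z')$. ∎

Let $K$ be the number of nominations and $B_{\rm crit}$ the number of critical blocks.

**Lemma 5.** We have $\mathbb ER=O(nL\rho)$, $\mathbb EK=O(nL)$ and $\phi\,\mathbb EB_{\rm crit}=O(nL)$.

*Proof.* We follow the entropy of the state $(x,p)$, which starts at zero. At all times, $x_i$ takes at most $2T+1$ values. Also $|p_i|-\frac12$ is a nonnegative integer with mean at most $\gamma T$, so its entropy is at most $1+\ln(1+\gamma T)$. The sign of $p_i$ adds at most $\ln2$. Thus the entropy of the state never exceeds $nL$.

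Consider the three parts of step $t$.

*Flip.* Apply Lemma 4 with $J$ the flipped particle, or $J=0$ if there is none. Put
$$w_i=20\phi\,\lambda_i(x^{t-1},s^t),\qquad w=\sum_iw_i .$$
These are functions of the new state $Z'=(x^{t-1},\tilde p^t)$. Take $\tilde P(i\mid Z')=w_i/(1+w)$ and $\tilde P(0\mid Z')=1/(1+w)$.

Suppose $J=i\neq0$. Then $P(J)=\phi/\tau$. By (2) and (D1), $d_{i,\ell}(x^{t-1}+s^t)=d_{i,\ell}(x^{t-1})\pm2$. So (6) gives $w_i/P(J)\ge20/7>e$. If $J=0$, we use $P(0)\le1$. Since $\ln(1+w)\le w$, the entropy changes by at least
$$\Pr(J\ne0)-\mathbb Ew .$$

*Move.* The map $(x,p)\mapsto(x+\operatorname{sgn}p,\,p)$ is a bijection, so the entropy is unchanged.

*Kick.* Apply Lemma 4 with $J=N^t$. Put $\eta=1/\rho$ and $b_i=\mathbf 1[g_i^tp_i^t<0]$. Both $b_i$ and $g^t$ are functions of the new state. Let $\tilde P$ be the product of Poisson distributions with means $(1+\eta b_i)|g_i^t|$. The logarithm in Lemma 4 is
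$$\sum_ib_i\bigl(N_i^t\ln(1+\eta)-\eta|g_i^t|\bigr).$$
A kick cannot increase the product of $g_i^t$ with the momentum of $i$. Hence $b_i=b_i^0+r_i^t$, where $b_i^0=\mathbf 1[g_i^t\tilde p_i^t<0]$ is known before the kick.

The terms with $b_i^0$ have total conditional expectation
$$\sum_ib_i^0|g_i^t|\bigl(\ln(1+\eta)-\eta\bigr)\ge-\gamma\eta^2/2 .$$
If $r_i^t=1$, then $N_i^t\ge1\ge2|g_i^t|$. As $\ln(1+\eta)\ge3\eta/4$, the terms with $r_i^t$ sum to at least $\frac\eta4\sum_ir_i^tN_i^t$.

Summing over all steps gives
$$nL\ \ge\ \mathbb EQ-20\phi\,\mathbb E\Lambda+\frac{\mathbb EY}{4\rho}-\frac{\gamma T}{2\rho^2}.$$
By (5), $20\phi\Lambda\le(n+Y+Q)/(8\rho)$. Also $\gamma T/(2\rho^2)\le n$. Therefore
$$\frac{\mathbb EQ}2+\frac{\mathbb EY}{8\rho}\le nL+2n .$$
It follows that $\mathbb EQ=O(nL)$, $\mathbb ER=O(nL\rho)$ and $\phi\,\mathbb E\Lambda=O(nL)$.

Next we count nominations that fail the test (2). By (6), the conditional probability of one at step $t$ is at most $7\phi\sum_i\lambda_i(x^{t-1},\operatorname{sgn}p^{t-1})$. With conditional probability at least $\frac12$, nobody is nominated, and then $s^t=\operatorname{sgn}p^{t-1}$. So the expected number of failed nominations is at most $14\phi\,\mathbb E\Lambda$, and
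$$\mathbb EK\le\mathbb EQ+14\phi\,\mathbb E\Lambda=O(nL).$$

Finally, $\mathbb EK=\mathbb E\sum_{t,i}q_i^t$. A critical block that is not cut off contributes exactly $\phi$ to this sum, and at most $n$ blocks are cut off. Thus $\phi\,\mathbb EB_{\rm crit}\le\mathbb EK+\phi n=O(nL)$. ∎

### 5.2 The output is nearly optimal

**Lemma 6.** In the scale of the original function, the output $S$ satisfies $\mathbb Ef(S)\le\min f+\varepsilon/10$.

*Proof.* By (F1),
$$\hat f(x^t)=\langle g^t,x^{t-1}+s^t\rangle\le\hat f(x^{t-1})+\langle g^t,s^t\rangle .$$
For the momenta,
$$|p_i^t|=s_i^tp_i^t+2r_i^t|p_i^t|\le s_i^tp_i^t+2r_i^tN_i^t .$$
Conditioned on the history before the kick, $\langle s^t,p^t\rangle$ has mean $\|\tilde p^t\|_1-\langle s^t,g^t\rangle$. Moreover $\|\tilde p^t\|_1=\|p^{t-1}\|_1$. When we add the bounds for position and momentum, the terms $\langle g^t,s^t\rangle$ cancel. Summing over $t$ gives
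$$\mathbb E\bigl[\hat f(x^T)+\|p^T\|_1\bigr]\le n/2+2\,\mathbb EY.\tag{7}$$

Let $\Xi=\sum_t\|\tilde p^t-p^{t-1}\|_1$ be the total change of momentum caused by flips. Then $\mathbb E\Xi\le2\,\mathbb E\sum_{t,i}q_i^t|p_i^{t-1}|$. Condition on the history at the start of a critical block of $i$. Its length is then fixed, and (3) gives $\mathbb E|p_i^{t-1}|\le\rho+m\le2\rho$ at each of its steps. By Lemma 5,
$$\mathbb E\Xi\le4\rho\phi\,\mathbb EB_{\rm crit}=O(nL\rho).$$

Let $S^*$ be a minimizer and put $z=2\cdot\mathbf 1_{S^*}-\mathbf 1$. By (F1),
$$\mathbb E\|p^T\|_1\ge\mathbb E\langle z,p^T\rangle\ge-\frac n2-\mathbb E\Xi-\sum_t\mathbb E\langle z,g^t\rangle\ge-\frac n2-\mathbb E\Xi-T\hat f(z).$$
Together with (7), this gives
$$\mathbb E\hat f(x^T/T)-\hat f(z)\le\frac{n+2\,\mathbb EY+\mathbb E\Xi}{T}=O(\gamma L/\rho).$$

The point $y=\frac12(x^T/T+\mathbf 1)$ lies in $[0,1]^n$ and has the same ordering as $x^T$. By (F2),
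$$f(S)-f(S^*)\le\hat f(y)-f(S^*)=\tfrac12\bigl(\hat f(x^T/T)-\hat f(z)\bigr).$$
In the original scale the expected error is $O(L/\rho)=O(\varepsilon/C)$. This is at most $\varepsilon/10$ for large $C$. ∎

### 5.3 There are few blocks

Call a block *eager* if it starts with $|p_i|<64L$, and *lazy* otherwise. Hot blocks are lazy. Let $B$ be the total number of blocks.

**Lemma 7.** There is an event $\mathcal G$ of probability at least $1-T^{-90}$ on which no kick in a lazy block changes a sign. Moreover, $\mathbb EB=O(nL^3\rho)$.

*Proof.* Fix a particle $i$ and an interval $I$ of steps. Put $\mu=\sum_{t\in I}|g_i^t|$ and $N=\sum_{t\in I}N_i^t$. Conditioning one step at a time shows that each of
$$e^{N-(e-1)\mu},\qquad e^{-N+(1-1/e)\mu},\qquad\mathbf 1[i\text{ has no alarm in }I]\,e^{4L\mu/\rho}$$
has expectation one. Let $\mathcal G$ be the event that, for all $i$ and $I$,
$$\mu/2-L\le N\le2\mu+L,\qquad\text{and}\qquad\mu\le\rho/4\ \text{ if $i$ has no alarm in $I$}.$$
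By Markov's inequality and a union bound, $\mathcal G$ fails with probability at most $3nT^2e^{-L}\le T^{-90}$.

Assume $\mathcal G$, and consider a lazy block with initial momentum $p$.

- If it is hot, then $\mu\le\rho/4+1$, so $N\le\rho/2+2+L<|p|$.
- If it is cold, then $\mu\le m\le|p|/4$ by (3), so $N\le|p|/2+L<|p|$.

Flips preserve absolute values, so no kick in the block changes the sign.

We now count blocks. At most $n$ have $\tau=T$. The expected number of hot blocks is at most
$$n+\mathbb E\sum_{t,i}A_i^t\le n+4L\gamma T/\rho=O(nL\rho).$$
Lemma 5 gives $\mathbb EB_{\rm crit}=O(nL^3\rho)$.

It remains to count productive blocks. At most $R$ of them contain the last step of a run. Any other one has full length and lies inside a run. Its kicks all have the same direction, and $\mu\ge m/2$. On $\mathcal G$, if its initial momentum is $p$, it receives
$$N\ge m/4-L\ge m/8\ge|p|/64$$
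kicks. So it multiplies $|p_i|$ by at least $65/64$ or by at most $63/64$.

Within a run, $s_i^tg_i^t$ is nondecreasing. Hence, before the last step of the run, $|p_i|$ is first nondecreasing and then nonincreasing. Cold blocks start with $|p_i|\in[\frac12,\rho]$. Each run therefore contains $O(\log\rho)=O(L)$ productive blocks, and there are $O(LR)$ in total on $\mathcal G$. Off $\mathcal G$, use $B\le nT$. Lemma 5 completes the proof. ∎

## 6. Two sampling tools

The first tool generates alarms.

**Lemma 8.** Suppose the particles move at unit speed, and there are $k\le2nT$ changes of direction, each reported when it occurs. With $\tilde O(n+k)$ queries and operations in total, one can maintain a sampler with the following property. At the current position $x$, a call returns each $i$ with probability exactly $|g_i(x)|/(2\gamma L)$, and otherwise returns nothing. A call costs $\tilde O(1)$ queries and operations.

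*Proof.* We partition the particles into groups. Each group has a common direction and a rank. To insert a particle, create a singleton group of rank zero. Whenever two groups have the same direction and rank, replace them by a newly built group of the next rank. Initially we insert all particles. When a particle changes direction, we delete it from its group and insert it again.

As in a binary counter, a group of rank $j$ accounts for $2^j$ insertions. So there are at most $L$ groups at any time, and all groups ever built have total size $O(L(n+k))$.

When a group is built, record $b_c=g_c(x)$ for each member $c$. Store the members in order in a balanced tree with partial sums of the $|b_c|$. The relative order of the surviving members never changes, since they move together.

Let $c_1,\dots,c_r$ be the current members of a group, in order. Put $U_j=\{c_1,\dots,c_j\}$ and $W=V\setminus U_r$. Both now and when the group was built, the predecessor set of $c_j$ lies between $U_{j-1}$ and $W\cup U_{j-1}$. Hence both $g_{c_j}(x)$ and $b_{c_j}$ lie between $f(c_j\mid W\cup U_{j-1})$ and $f(c_j\mid U_{j-1})$. It follows that
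$$|g_{c_j}(x)|\le v_j:=|b_{c_j}|+f(c_j\mid U_{j-1})-f(c_j\mid W\cup U_{j-1}).$$
The partial sums telescope:
$$\sum_{h\le j}v_h=\sum_{h\le j}|b_{c_h}|+f(U_j)-f(W\cup U_j)+f(W)\le2\gamma .$$
Each partial sum costs three queries.

To sample, choose each group with probability $1/L$, and no group with the remaining probability. Draw a uniform number in $[0,2\gamma]$ and locate it among the partial sums by binary search. This selects $c_j$ with probability $v_j/(2\gamma)$. Return the selected $c_j$ with probability $|g_{c_j}(x)|/v_j$. ∎

The second tool simulates many kicks at once.

**Lemma 9.** Let $h:I\to[0,1]$ be monotone on an interval $I$ of at most $T$ integers, and let $\mu=\sum_{t\in I}h(t)$. With $L^{O(1)}(1+\mu^{1/3})$ evaluations of $h$ and operations, one can sample from a distribution within total variation distance $T^{-10}$ of $\mathrm{Poi}(\mu)$.

*Proof.* By reversing and padding with zeros, assume that $h$ is nonincreasing on $\{1,\dots,T\}$.

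*A crude estimate.* Put $\bar h(t)=h(2^{\lfloor\log_2t\rfloor})$. Then $h(t)\le\bar h(t)\le h(\lceil t/2\rceil)$. So $O(L)$ evaluations give $\bar\mu=\sum_t\bar h(t)\in[\mu,2\mu]$.

If $\bar\mu\le L^4$, draw a Poisson process with intensity $\bar h$. Keep each point $t$ with probability $h(t)/\bar h(t)$, and return the number kept. Give up if there are more than $2\bar\mu+L$ points, which has probability at most $e^{-L}$. From now on assume $\bar\mu>L^4$.

*An accurate unbiased estimate.* Put $\beta=\bar\mu^{1/3}/L^4$, so that $\beta\le\mu$. Write $\operatorname{osc}(J)=\max_Jh-\min_Jh$. Starting from $\{1,\dots,T\}$, recursively bisect every interval $J$ with $|J|\operatorname{osc}(J)>\beta$.

Suppose that $k$ intervals of the same length are bisected. On the $j$-th of them from the left, $h$ is at least the sum of the oscillations of the $k-j$ later ones. Therefore $\mu\ge\beta k(k-1)/2$, and $k\le3\sqrt{\mu/\beta}$. Summing over lengths, the final partition has at most
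$$L\sqrt{\mu/\beta}\le L^3\mu^{1/3}$$
parts.

Choose an independent uniform point $t_J$ in each part $J$, and put $X=\sum_J|J|h(t_J)$. Then $\mathbb EX=\mu$. Each summand ranges over an interval of length at most $\beta$. The squares of these lengths sum to at most $L\mu^{1/2}\beta^{3/2}\le\sqrt2\,\mu/L^5$. Hoeffding's inequality gives
$$\Pr\bigl(|X-\mu|>\sqrt\mu/L^2\bigr)\le2e^{-L}.\tag{8}$$

*Rejection sampling.* Let $\nu$ be one sample of $X$. At a cost of $2e^{-L}$ in total variation, assume $|\nu-\mu|\le\sqrt\mu/L^2$, and condition on $\nu$. Then $\nu\ge\mu/2\ge L^4/4$. Put $r=\sqrt\nu/(4L)$.

Let $\xi$ be a fresh sample of $X-\nu$, clipped to $[-r/8,r/8]$, and put $\theta=\mathbb E\xi$. Since $2\sqrt\mu/L^2\le r/8$, clipping occurs with probability at most $2e^{-L}$ by (8). It changes the value by at most $T$. So
$$|\nu+\theta-\mu|\le2Te^{-L}.\tag{9}$$

Call an integer $k$ *typical* if $|k-\nu|\le L\sqrt\nu$. A typical $k$ lies in $[0,2\nu]$. The ratio of the probabilities of $k$ under $\mathrm{Poi}(\nu+z)$ and $\mathrm{Poi}(\nu)$ is
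$$\Psi_k(z)=e^{-z}(1+z/\nu)^k=\sum_{j\ge0}c_jz^j,\qquad c_0=1 .$$
For typical $k$ and complex $z$ with $|z|\le r$,
$$|\log\Psi_k(z)|\le\frac{r|k-\nu|}\nu+\frac{kr^2}{\nu^2}\le\frac12 .$$
Cauchy's estimate gives $|c_j|\le2r^{-j}$. With independent copies $\xi_1,\dots,\xi_L$ of $\xi$, put
$$\widehat\Psi_k=1+\sum_{j=1}^Lc_j\,\xi_1\cdots\xi_j .$$
Then $\widehat\Psi_k\in[\frac57,\frac97]$ and $|\mathbb E\widehat\Psi_k-\Psi_k(\theta)|\le8^{-L}$. The coefficients are computed by multiplying two power series.

A *trial* draws $k\sim\mathrm{Poi}(\nu)$. It rejects if $k$ is not typical, and otherwise accepts with probability $\widehat\Psi_k/2$. Run up to $L$ independent trials and return the first accepted value.

By the Poisson Chernoff bound, $\mathrm{Poi}(\nu+\theta)$ gives mass at most $e^{-L}$ to atypical integers. So the subprobability distribution of the value accepted in one trial is within $2e^{-L}$ of $\frac12\mathrm{Poi}(\nu+\theta)$ in $\ell_1$. In particular, all trials fail with probability at most $(2/3)^L$. The total variation distance between two Poisson distributions is at most the difference of their means. With (9), the total error is
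$$O(Te^{-L})+(2/3)^L\le T^{-10}.$$
We used $O(L^2)$ samples of $X$, which gives the stated cost. ∎

## 7. Simulation and proof of Theorem 1

### 7.1 Deferring the kicks

Cut each lazy block before every step at which its particle is flipped, and call the pieces *segments*. There are at most $B+Q$ segments.

The *deferred process* is the process of Section 4 with one change. The kicks of a segment are drawn but concealed. Their signed total is added to the momentum when the segment ends, before any flip that follows it.

Run the two processes with the same random numbers. On $\mathcal G$, no concealed kick changes a sign, by Lemma 7. By induction on the steps, the two processes then have the same directions, positions, blocks, flips and output.

In the deferred process, a concealed kick influences nothing until its segment ends. In particular, it does not influence when the segment ends. Conditioned on everything revealed by then, the kicks of the segment are independent Poisson variables with means $|g_i^t|$. We may therefore draw their signed total at the end of the segment. It is $N_--N_+$, where $N_+$ and $N_-$ are independent and
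$$N_\pm\sim\mathrm{Poi}(\mu_\pm),\qquad\mu_\pm=\sum_{t\in\text{segment}}\max\{\pm g_i^t,0\}.$$

The particle keeps its direction throughout the segment. By (F4), both summands are monotone in $t$. **The algorithm is the deferred process, with $N_+$ and $N_-$ drawn by Lemma 9.** There are at most $2nT$ such draws. So the algorithm can be coupled to agree with the deferred process except with probability $2nT\cdot T^{-10}$.

### 7.2 Implementation

The algorithm does not visit all $T$ steps. It jumps from one event to the next using a priority queue.

**Positions.** Keep the particles of each direction in a sorted tree, keyed by $x_i^t-s_it$ and then by index. A key changes only when its particle changes direction. Make the two trees persistent [DSST], so that past versions remain available. This costs $\tilde O(R)$ operations in total.

At any present or past time $t$, the predecessors of $i$ at $x^t+ke_i$ consist of one prefix of each tree, with $i$ removed. Hence $g_i(x^t+ke_i)$ costs two queries and $\tilde O(1)$ operations. In particular, starting and classifying a block costs $\tilde O(1)$, and so does each evaluation requested by Lemma 9.

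**Nominations.** The probabilities $q_i^t$ change only when a block starts. Store them in a tree of partial sums. Redraw the geometric waiting time for the next nomination after each change and after each nomination. By (D4), the test (2) takes two binary searches with $O(L)$ queries each. The total cost is $\tilde O(B+K)$.

**Eager blocks.** Generate candidate kicks by a Poisson process of rate $m/\tau$ per step. Keep a candidate at step $t$ with probability $|g_i^t|\tau/m$, which is at most one by (3). This produces exactly the required kicks. An eager block has $m\le16L$, so it has at most $16L$ candidates in expectation. We may generate these kicks in the same way in the process of Section 4. There the expected total number of candidates is at most $16L\,\mathbb EB$.

**Alarms.** Call the sampler of Lemma 8 at the points of a Poisson process of rate $8\gamma L^2/\rho$ per step. By Poisson thinning, the numbers of calls returning each $i$ at step $t$ are independent Poisson variables with means $4L|g_i^t|/\rho$, as required. The expected number of calls is $O(nL^2\rho)$. Maintaining the sampler costs $\tilde O(R)$.

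**Segments.** There are at most $2(B+Q)$ calls to Lemma 9. Their means sum to at most
$$\sum_t\|g^t\|_1\le\gamma T\le2n\rho^2 .$$
For every $\mu\ge0$ we have $\mu^{1/3}\le\rho^{1/3}+\mu\rho^{-2/3}$. So these calls have total cost
$$\tilde O\bigl((B+Q)\rho^{1/3}+n\rho^{4/3}\bigr).$$

**Output.** Finding the best prefix costs $\tilde O(n)$.

### 7.3 Conclusion

Evaluate the above cost bounds on the process of Section 4. By Lemmas 5 and 7, the segments have expected cost $\tilde O(n\rho^{4/3})$, and everything else has expected cost $\tilde O(n\rho)$. Stop the algorithm, returning $\emptyset$, if its cost exceeds ten times the resulting bound. Since $\rho=\tilde O(1/\varepsilon)$, it always uses $\tilde O(n/\varepsilon^{4/3})$ queries and operations.

The algorithm succeeds unless one of the following occurs.

1. The process of Section 4 has error greater than $\varepsilon$. By Lemma 6 and Markov's inequality, this has probability at most $1/10$.
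2. Its cost exceeds the cutoff. This has probability at most $1/10$.
3. The coupling with the algorithm fails. This has probability at most $T^{-90}+2nT^{-9}<1/10$.

So the success probability is at least $2/3$.

Finally, suppose each marginal takes at most $D$ values. On a segment, $g_i^t$ is then a monotone step function with at most $D$ pieces. Binary search finds the pieces with $O(DL)$ queries. We can compute $\mu_\pm$ exactly and draw $N_\pm$ directly, so the segments cost $\tilde O(D(B+Q))$. The same argument gives the bound $\tilde O(nD/\varepsilon)$. This proves Theorem 1. ∎

## References

- **[ALS]** B. Axelrod, Y. P. Liu, A. Sidford. Near-optimal approximate discrete and continuous submodular function minimization. SODA 2020. arXiv:1909.00171.
- **[BR]** A. Beskos, G. O. Roberts. Exact simulation of diffusions. *Ann. Appl. Probab.* 15, 2005.
- **[BS]** J. L. Bentley, J. B. Saxe. Decomposable searching problems I: static-to-dynamic transformation. *J. Algorithms* 1, 1980.
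- **[Bub]** S. Bubeck. Convex optimization: algorithms and complexity. *Found. Trends Mach. Learn.* 8, 2015.
- **[CCDR]** F. Chen, S. Chewi, C. Daskalakis, A. Rakhlin. High-accuracy log-concave sampling with stochastic queries. arXiv:2602.14342, 2026.
- **[CLSW]** D. Chakrabarty, Y. T. Lee, A. Sidford, S. C. Wong. Subquadratic submodular function minimization. STOC 2017. arXiv:1610.09800.
- **[DSST]** J. Driscoll, N. Sarnak, D. Sleator, R. Tarjan. Making data structures persistent. *J. Comput. Syst. Sci.* 38, 1989.
- **[Edm]** J. Edmonds. Submodular functions, matroids, and certain polyhedra. In *Combinatorial Structures and Their Applications*, 1970.
- **[EN]** A. Ene, H. L. Nguyen. A faster strongly polynomial time algorithm for submodular function minimization. arXiv:2610.25403, 2026.
- **[Har]** C. Harris. On the rate of convergence of continuous-time fictitious play. *Games Econ. Behav.* 22, 1998.
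- **[HK]** E. Hazan, S. Kale. Online submodular minimization. *J. Mach. Learn. Res.* 13, 2012.
- **[HRRS]** Y. Hamoudi, P. Rebentrost, A. Rosmanis, M. Santha. Quantum and classical algorithms for approximate submodular function minimization. *Quantum Inf. Comput.* 19, 2019.
- **[JB]** S. Jegelka, J. Bilmes. Online submodular minimization for combinatorial structures. ICML 2011.
- **[Jia]** H. Jiang. Minimizing convex functions with rational minimizers. arXiv:2007.01445.
- **[Lov]** L. Lovász. Submodular functions and convexity. In *Mathematical Programming: The State of the Art*, 1983.
- **[LSW]** Y. T. Lee, A. Sidford, S. C. Wong. A faster cutting plane method and its implications for combinatorial and convex optimization. FOCS 2015.
- **[LZ]** T. Lyons, W. Zheng. A crossing estimate for the canonical process on a Dirichlet space and a tightness result. *Astérisque* 157–158, 1988.
- **[NDL]** A. Nishimura, D. Dunson, J. Lu. Discontinuous Hamiltonian Monte Carlo for discrete parameters and discontinuous likelihoods. *Biometrika* 107, 2020.
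- **[Nov]** E. Novak. Quadrature formulas for monotone functions. *Proc. Amer. Math. Soc.* 115, 1992.
- **[OvS]** G. Ostrovski, S. van Strien. Piecewise linear Hamiltonian flows associated to zero-sum games: transition combinatorics and questions on ergodicity. *Regul. Chaotic Dyn.* 16, 2011.
- **[Vai]** P. M. Vaidya. A new algorithm for minimizing convex functions over convex sets. *Math. Program.* 73, 1996.
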